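\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\pl}{\partial_{\lambda}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Schr\"odinger-Maxwell and non-variational Lane-Emden systems]{Sharp Liouville theorems for static Schr\"odinger-Maxwell and non-variational Lane-Emden systems in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cooperative systems $-\Delta u_i=c_i\prod_j u_j^{p_{ij}}$ in $\R^3$ and $\R^4$, with any number of components and real exponents $p_{ij}\in\{0\}\cup[1,\infty)$. We prove that the Liouville property for arbitrary positive solutions is equivalent to the Liouville property for radial solutions, and to the solvability of the Dirichlet problem in a ball (Theorem \ref{ThmA}). No variational structure, conformal invariance or condition at infinity is assumed. This characterizes the exact critical curve of the static Schr\"odinger-Maxwell system $-\Delta u=vu^q$, $-\Delta v=u^p$ (Theorem \ref{ThmB}). The proof rests on a comparison principle between non-radial and radial functions that is stable under products, real powers and the Newton potential (Theorem \ref{ThmC}).
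\end{abstract}

\maketitle

{\small {\bf Keywords:} Liouville theorems; Schr\"odinger-Maxwell equations; Non-variational systems; Critical curve; Universal estimates; Log-convexity.

{\bf 2020 MSC} Primary: 35B53; Secondary: 35J47, 35B45.}

\section{Introduction}

The first subject of this paper is the system
\begin{equation}\label{S}
-\Delta u_i=c_i\prod_{j=1}^m u_j^{p_{ij}}\quad\text{in }\R^n,\qquad i=1,\dots,m,
\end{equation}
where $n\in\{3,4\}$, $m\geq1$, $c=(c_1,\dots,c_m)\in[0,\infty)^m\setminus\{0\}$, and the matrix $P=(p_{ij})$ satisfies
\begin{equation}\label{P}
p_{ij}\in\{0\}\cup[1,\infty),\qquad\text{no row of $P$ vanishes}.
\end{equation}
A positive solution is a $C^2$ solution all of whose components are positive. We also treat combined nonlinearities. We say that $f=(f_1,\dots,f_m)$ is \emph{dominated by $P$} if each $f_i(u)$ is a finite sum of terms $a\prod_ju_j^{e_j}$ with $a\geq0$ and $e_j\in\{0\}\cup[1,p_{ij}]$. We write $p_S=\frac{n+2}{n-2}$.

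The equation $-\Delta u=u^p$ has no positive solution for $1\leq p<p_S$, by the theorem of Gidas and Spruck \cite{GS}. Caffarelli, Gidas and Spruck \cite{CGS} classified the solutions for $p=p_S$. For the system $-\Delta u=v^p$, $-\Delta v=u^q$, Mitidieri \cite{Mi} excluded radial solutions below the critical hyperbola, and the Lane-Emden conjecture predicted the same threshold for all solutions. This was proved for $n=3$ by Serrin and Zou \cite{SZ} and Pol\'a\v{c}ik, Quittner and Souplet \cite{PQS}, for $n=4$ by Souplet \cite{So}, and in all dimensions in a recent preprint of OpenAI \cite{OAI}. Fractional and Hartree versions \cite{MW,H} and the classification on the hyperbola \cite{GHPY} have followed. These systems are variational, and the critical curve is read off from a Pohozaev identity.

For a general matrix $P$ there is no such identity, and three methods are available for non-radial solutions. Arguments that apply to supersolutions (see \cite{AS}) stop at exponents of Serrin type. Some special systems reduce to one equation because their components are proportional (see \cite{MSS}). The method of moving spheres, applied to cooperative systems by Reichel and Zou \cite{RZ}, requires every equation to be at most critical by itself, that is, $\sum_jp_{ij}\leq p_S$ for all $i$. It does not allow a subcritical equation to compensate for a supercritical one.

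Radial solutions are much better understood. Shooting arguments relate their existence to the Dirichlet problem in the unit ball $B_1$,
\begin{equation}\label{D}
-\Delta U_i=c_i\prod_{j=1}^mU_j^{p_{ij}},\quad U_i>0\quad\text{in }B_1,\qquad U_i=0\quad\text{on }\partial B_1;
\end{equation}
see Bidaut-V\'eron and Giacomini \cite{BG} and Li \cite{Li}. No formula for the radial threshold is known in general. The natural form of the Lane-Emden conjecture for \eqref{S} is therefore that this threshold, whatever it is, is also the threshold for non-radial solutions. Our main theorem proves this in dimensions three and four.

\begin{thm}\label{ThmA}
Assume $n\in\{3,4\}$ and \eqref{P}. The following statements are equivalent.
\begin{itemize}
\item[(a)] For some $c$, problem \eqref{D} has a radial solution.
\item[(b)] For every $c$, system \eqref{S} has no positive solution.
\item[(c)] For every $c$, system \eqref{S} has no positive radial solution.
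\end{itemize}
Suppose that they hold and that $f$ is dominated by $P$. Then every positive solution of $-\Delta u=f(u)$ in an open set $\Omega\subset\R^n$ satisfies
\begin{equation}\label{UE}
\frac{|\nabla u_i|^2}{u_i^2}+\frac{f_i(u)}{u_i}\leq\frac{C}{\dist(x,\partial\Omega)^2},\qquad i=1,\dots,m,
\end{equation}
where $C$ depends only on $n$ and the exponents. In particular, $u$ is constant if $\Omega=\R^n$.
\end{thm}

\begin{rem}
The implication (c)$\Rightarrow$(a) is a shooting argument of the kind used in \cite{BG,Li}. The new statements are (a)$\Rightarrow$(b) and \eqref{UE}. They reduce the Liouville problem to a question about ordinary differential equations. In particular, any radial nonexistence theorem that gives (c) now holds without symmetry.
\end{rem}

We describe the proof. A radial function $\varphi(|x|^2)$ has the natural extension $\varphi(|x|^2+\lambda)$ to the half-space $\lambda\geq0$. Increasing $\lambda$ has the same effect as moving away from the center, but it makes sense when there is no center. We therefore extend each $u_i$ to a function $\Phi_i(x,\lambda)$ that is log-convex in the variables $(x,|x|^2+\lambda)$, and compare its rate of decay in $\lambda$ with that of a radial profile.

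The comparison is made weakly, against all log-convex test functions. A test function can absorb the factor $\Phi^{p-1}$ produced by the chain rule, so the comparison passes to products and real powers. It passes through the Newton potential because of a positivity property of a four-dimensional pairing (Lemma \ref{pair}) and a radial maximum principle (Lemma \ref{radial}). If \eqref{D} is solvable, each passage through the system widens the profiles by a fixed factor while leaving $u$ unchanged. This forces $u$ to be constant.

Several ingredients have antecedents. Bennett and Bez \cite{BB} studied log-convexity inequalities that are closed under the heat flow and algebraic operations. Andrews and Clutterbuck \cite{AC} compared logarithmic derivatives with those of a one-dimensional model. The operators in the variable $\lambda$ come from squared Bessel processes (see \cite{GY}). Our pairing was suggested by correlation inequalities for Gaussian mixtures, as used by Buchholz \cite{Bu} and Sellke \cite{Se}. The passage to \eqref{UE} is the doubling argument of \cite{PQS}.

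Our main application is the static Schr\"odinger-Maxwell system
\begin{equation}\label{SM}
-\Delta u=vu^q,\qquad-\Delta v=u^p\qquad\text{in }\R^n,
\end{equation}
which, up to a constant factor, contains the equation $-\Delta u=(|x|^{2-n}\ast u^p)u^q$. Dai and Liu \cite[Corollary 1.5]{DL} proved that for $p=p_S$ there is no positive solution if $0<q<\frac4{n-2}$, and that the solutions for $q=\frac4{n-2}$ are the standard bubbles. Dai, Liu and Qin \cite{DLQ} extended this, for the equation, to the rectangle $p\leq p_S$, $q\leq\frac4{n-2}$. Both papers also treat fractional orders and all dimensions. For $n=3,4$ we replace the rectangle by the exact critical curve.

\begin{thm}\label{ThmB}
Assume $n\in\{3,4\}$. There is a nonincreasing function $q_*:(0,\infty)\to[\frac{6-n}{n-2},p_S]$ with $q_*(p_S)=\frac4{n-2}$ such that the following hold for every $p>0$.
\begin{itemize}
\item[(i)] If $0<q<q_*(p)$, then \eqref{SM} has no positive solution.
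\item[(ii)] If $q_*(p)\leq q<\max\{p_S,p+1\}$, then \eqref{SM} has a positive radial solution.
\end{itemize}
For $p,q\geq1$, one has $q<q_*(p)$ if and only if the Dirichlet problem for \eqref{SM} in a ball has a positive radial solution. In that case, positive solutions in any open set $\Omega$ satisfy $u\leq C\dist(x,\partial\Omega)^{-4/(p+q-1)}$.
\end{thm}

\begin{rem}
In $\R^3$, part (i) covers all $q<3$, however large $p$ is. If $p\geq1$ and $1\leq\tilde q\leq q<q_*(p)$, Theorem \ref{ThmA} shows that nonexistence persists when a nonnegative multiple of $u^{\tilde q}$ is added to the first equation.
\end{rem}

Theorem \ref{ThmA} also applies to cyclic Lane-Emden systems and to Emden-Fowler systems of the type studied in \cite{BG}.

\begin{cor}\label{Cor}
Assume $n\in\{3,4\}$. Each of the following systems has a positive solution in $\R^n$ if and only if it has a positive radial solution:
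\begin{itemize}
\item[(i)] $-\Delta u_i=u_{i+1}^{p_i}$ for $i=1,\dots,m$, where $u_{m+1}=u_1$ and all $p_i>0$;
\item[(ii)] $-\Delta u=u^av^p$, $-\Delta v=u^qv^b$, where $p,q\geq1$ and $a,b\in\{0\}\cup[1,p_S)$.
\end{itemize}
\end{cor}

\begin{rem}
Our proof does not cover $n\geq5$, fractional Laplacians, or exponents $p_{ij}\in(0,1)$ in \eqref{S}. The pairing in dimension $d$ would involve $d/2$ derivatives, and convexity controls only two. We do not classify the solutions on the curve $q=q_*(p)$, and we do not treat \eqref{SM} for $q\geq\max\{p_S,p+1\}$.
\end{rem}

Section 2 contains the proof of Theorem \ref{ThmA}. Theorem \ref{ThmB} and Corollary \ref{Cor} are deduced from it in Sections 3 and 4.

The letter $C$ stands for positive constants that may change at each occurrence. The Newton potential is $Ig=\int_0^\infty e^{t\Delta}g\,dt$. We use the Riesz decomposition: a positive superharmonic $u\in C^2(\R^n)$ equals $I(-\Delta u)+\ell$ for a constant $\ell\geq0$.

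\section{Proof of Theorem \ref{ThmA}}

\subsection{Log-convex extensions}

Let $\HH_d=\R^d\times[0,\infty)$, with points $(x,\lambda)$. The operators $\nabla$ and $\Delta$ act on $x$. The map $(x,\lambda)\mapsto(x,|x|^2+\lambda)$ identifies $\HH_d$ with a solid paraboloid. The constant vector fields on this paraboloid are the commuting operators
\begin{equation}\label{fields}
D=\sum_{j=1}^da_j(\partial_j-2x_j\pl)+b\,\pl,\qquad a\in\R^d,\ b\in\R.
\end{equation}
We call a smooth function $\Phi>0$ on $\HH_d$ \emph{admissible} if $\Phi_\lambda\leq0$ and $\log\Phi$ is convex on the paraboloid. Since
\[
(D-\kappa)^2\Phi=\Phi\left[D^2\log\Phi+(D\log\Phi-\kappa)^2\right],
\]
the convexity condition is equivalent to
\begin{equation}\label{lc}
(D-\kappa)^2\Phi\geq0\quad\text{for all $D$ of the form \eqref{fields} and all $\kappa\in\R$}.
\end{equation}
Sums, products and nonnegative powers of admissible functions are admissible.

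Fix $x^0$ and take $D=\sum_ja_j(\partial_j-2(x_j-x^0_j)\pl)+b\pl$, $\kappa=0$. At $x=x^0$, condition \eqref{lc} reads
\[
\sum_{i,j}a_ia_j(\partial_i\partial_j\Phi-2\delta_{ij}\Phi_\lambda)+2b\,a\cdot\nabla\Phi_\lambda+b^2\Phi_{\lambda\lambda}\geq0.
\]
Hence an admissible function satisfies
\begin{equation}\label{hess}
\Phi_{\lambda\lambda}\geq0,\qquad\Delta\Phi-2d\,\Phi_\lambda\geq0,\qquad|\nabla\Phi_\lambda|^2\leq\Phi_{\lambda\lambda}(\Delta\Phi-2d\,\Phi_\lambda).
\end{equation}

We call a smooth function on $\HH_d$ \emph{tame} if it and each of its derivatives are bounded by $Ce^{C|x|}$, where $C$ may depend on the derivative but not on $\lambda$. For $t>0$ and a function $\varphi$ of $\lambda$, put
\[
M_0\varphi=\varphi(0),\qquad M_j\varphi=\int_0^\infty\varphi(4ts)\frac{s^{j-1}e^{-s}}{(j-1)!}\,ds\quad(j\geq1).
\]
For integers $k\geq0$ define the averaging operator
\[
T^k_t\varphi(\lambda)=e^{-\lambda/4t}\sum_{j=0}^\infty\frac{(\lambda/4t)^j}{j!}M_{j+k}\varphi.
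\]
This is the squared Bessel semigroup of dimension $2k$. Integration by parts gives $M_{j+1}\varphi-M_j\varphi=4tM_{j+1}\varphi'$, and therefore
\begin{equation}\label{rec}
T^k_t=T^{k+1}_t(1-4t\pl),\qquad\pl T^k_t=T_t^{k+1}\pl.
\end{equation}
We use the first identity to define $T_t^{-1}$ and $T_t^{-2}$. Both identities then hold for all $k\geq-2$. Finally, set $Q^k_t=e^{t\Delta}T^k_t$. The operators $Q_t^{-1}$ and $Q_t^{-2}$ do not preserve positivity in general, but they preserve admissibility.

\begin{lem}\label{flow}
Let $k\geq-2$ and let $\Phi$ be tame on $\HH_d$.
\begin{itemize}
\item[(i)] $(D-\kappa)Q^k_t\Phi=Q^{k+1}_t(D+4t\kappa\pl-\kappa)\Phi$ for all $D$ as in \eqref{fields} and all $\kappa\in\R$.
\item[(ii)] $\partial_tQ^k_t\Phi=(\Delta+4\lambda\pl^2+4k\pl)Q^k_t\Phi$, and $Q_t^k\Phi\to\Phi$ in $C^\infty_{loc}(\HH_d)$ as $t\to0$.
\item[(iii)] If $\Phi$ is admissible, so is $Q^k_t\Phi$.
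\end{itemize}
\end{lem}

\begin{proof}
We drop the subscript $t$.

(i) By \eqref{rec} and the identity $x_je^{t\Delta}=e^{t\Delta}(x_j-2t\partial_j)$,
\begin{align*}
(\partial_j-2x_j\pl)Q^k&=Q^{k+1}\left[(1-4t\pl)\partial_j-2(x_j-2t\partial_j)\pl\right]\\
&=Q^{k+1}(\partial_j-2x_j\pl).
\end{align*}
Thus $DQ^k=Q^{k+1}D$. Now subtract $\kappa Q^k=\kappa Q^{k+1}(1-4t\pl)$.

(ii) From $M_j(\lambda\psi)=4tjM_{j+1}\psi$ we get, for $k\geq0$,
\[
T^k(\lambda\psi)=\lambda T^{k+2}\psi+4tk\,T^{k+1}\psi.
\]
This formula descends to $k=-1,-2$, because $(1-4t\pl)(\lambda\psi)=\lambda(1-4t\pl)\psi-4t\psi$. Scaling gives $(t\partial_t+\lambda\pl)T^k\varphi=T^k(\lambda\varphi')$. Consequently
\[
t\,\partial_tT^k\varphi=\lambda(T^{k+2}-T^{k+1})\varphi'+4tk\,T^{k+1}\varphi'=t(4\lambda\pl^2+4k\pl)T^k\varphi,
\]
which proves the equation. For $k\geq0$ the operators $Q^k$ are approximate identities as $t\to0$. The convergence of the derivatives, and the cases $k<0$, follow from \eqref{rec}.

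(iii) Since $k+2\geq0$, the operator $Q^{k+2}$ preserves positivity. By \eqref{rec}, \eqref{hess}, \eqref{lc} and (i),
\begin{align*}
Q^k\Phi&=Q^{k+2}(\Phi-8t\Phi_\lambda+16t^2\Phi_{\lambda\lambda})>0,\\
\pl Q^k\Phi&=Q^{k+2}(\Phi_\lambda-4t\Phi_{\lambda\lambda})\leq0,\\
(D-\kappa)^2Q^k\Phi&=Q^{k+2}(D+4t\kappa\pl-\kappa)^2\Phi\geq0.\qedhere
\end{align*}
\end{proof}

Let $\mathcal K$ be the set of admissible functions $\Phi$ on $\HH_n$ such that $|\partial^\beta\Phi|\leq C_\beta\Phi$ for every derivative $\partial^\beta$ in $(x,\lambda)$. Its elements are tame, and $\mathcal K$ is closed under sums, products and nonnegative powers. We extend the Newton potential by
\[
G\Phi=\int_0^\infty Q^0_t\Phi\,dt.
\]

\begin{lem}\label{green}
Let $\Phi\in\mathcal K$ and $g=\Phi(\cdot,0)$, and suppose that $Ig$ is finite. Then $G\Phi\in\mathcal K$ and $G\Phi(\cdot,0)=Ig$.
\end{lem}

\begin{proof}
We have $Q_t^0\Phi(\cdot,0)=e^{t\Delta}g$. Since $\Phi_\lambda\leq0$, \eqref{rec} gives $Q_t^j\Phi\leq Q_t^0\Phi\leq e^{t\Delta}g$ for $j\geq0$. Also $g(x+z)\leq e^{C|x|}g(z)$. Therefore
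\begin{equation}\label{dom}
|\partial_x^\beta\pl^jQ^0_t\Phi|=|Q^j_t\partial_x^\beta\pl^j\Phi|\leq CQ^0_t\Phi\leq Ce^{C|x|}(e^{t\Delta}g)(0),
\end{equation}
with $C$ independent of $t$. The right side is integrable in $t$, so we may differentiate under the integral. The conclusion follows from \eqref{dom}, \eqref{lc} and Lemma \ref{flow}(iii).
\end{proof}

\subsection{A pairing in dimension four}

Let $\mathcal T$ be the set of admissible functions $\Psi$ on $\HH_4$ such that, for some $a>0$, the function $\Psi$ and each of its derivatives are $O(e^{-a|x|^2})$ uniformly in $\lambda$. For $\Psi\in\mathcal T$ define
\[
\langle\Psi,\Theta\rangle=\frac1{\pi^2}\int_{\R^4}\pl^2(\Psi\Theta)(x,0)\,dx,\qquad\Psi_t=Q^{-2}_t\Psi,\qquad\Psi_0=\Psi.
\]
The pairing depends only on the product $\Psi\Theta$. By Lemma \ref{flow} and the formula
\[
\partial_x^\beta\pl^j\Psi_t=Q_t^j(1-4t\pl)^2\partial^\beta_x\pl^j\Psi,
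\]
we have $\Psi_t\in\mathcal T$, with bounds that are uniform for bounded $t$. Moreover,
\[
\partial_t\Psi_t=\mathcal L\Psi_t,\qquad\mathcal L:=\Delta+4\lambda\pl^2-8\pl.
\]

\begin{lem}\label{pair}
Let $\Psi\in\mathcal T$ and let $\Theta$ be tame on $\HH_4$. Then $\langle\mathcal L\Psi,\Theta\rangle=\langle\Psi,\mathcal L\Theta\rangle$. If $\Theta$ is also admissible, then $\langle\Psi_t,\Theta\rangle$ is nonnegative and nondecreasing in $t\geq0$.
\end{lem}

\begin{proof}
At $\lambda=0$ we have
\[
\mathcal L\Theta=\Delta\Theta-8\Theta_\lambda,\qquad\pl\mathcal L\Theta=\Delta\Theta_\lambda-4\Theta_{\lambda\lambda},\qquad\pl^2\mathcal L\Theta=\Delta\Theta_{\lambda\lambda}.
\]
Expanding $\pl^2(\Psi\mathcal L\Theta)$ and integrating by parts in $x$, we obtain
\begin{multline*}
\pi^2\langle\Psi,\mathcal L\Theta\rangle=\int_{\R^4}\big[\Psi_{\lambda\lambda}(\Delta\Theta-8\Theta_\lambda)+\Theta_{\lambda\lambda}(\Delta\Psi-8\Psi_\lambda)\\
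-2\nabla\Psi_\lambda\cdot\nabla\Theta_\lambda\big](x,0)\,dx.
\end{multline*}
This expression is symmetric in $\Psi$ and $\Theta$. If both are admissible, the integrand is nonnegative by \eqref{hess} with $d=4$ and the inequality between the arithmetic and geometric means. Hence $\frac d{dt}\langle\Psi_t,\Theta\rangle=\langle\Psi_t,\mathcal L\Theta\rangle\geq0$. Finally, $\langle\Psi_t,\Theta\rangle\geq0$ by \eqref{hess}, since $\Psi_t\Theta$ is admissible.
\end{proof}

We now use the assumption $n\leq4$. For a function $\Phi$ on $\HH_n$ and $y\in\R^n$, define a function on $\HH_4$ by
\[
\Phi^y(x,x',\lambda)=\Phi(x,|x'|^2+\lambda+|y|^2),\qquad x\in\R^n,\ x'\in\R^{4-n}.
\]
The variable $x'$ is absent if $n=4$. In the coordinates of the paraboloids, this is composition with an affine map. So if $\Phi\in\mathcal K$, then $\Phi^y$ is admissible and tame, and $\Psi\Phi^y\in\mathcal T$ for all $\Psi\in\mathcal T$.

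\begin{lem}\label{inter}
Let $\Phi$ be as in Lemma \ref{green}, let $\Psi\in\mathcal T$, and put $N(y,t)=\langle\Psi_t,\Phi^y\rangle$. Then
\[
\langle\Psi,(G\Phi)^y\rangle=\int_0^\infty e^{t\Delta}[N(\cdot,t)](y)\,dt,\qquad y\in\R^n.
\]
\end{lem}

\begin{proof}
Let $\Xi=Q^0_s\Phi$. The chain rule gives
\[
(\Delta_{x'}+\Delta_y)\Xi^y=4(|x'|^2+|y|^2)(\Xi_{\lambda\lambda})^y+8(\Xi_\lambda)^y.
\]
Hence, by Lemma \ref{flow}(ii),
\[
(\mathcal L+\Delta_y)\Xi^y=(\Delta\Xi+4\lambda\Xi_{\lambda\lambda})^y=\partial_s\Xi^y.
\]
Fix $t>0$. The function $J(y,s)=\langle\Psi_{t-s},(Q_s^0\Phi)^y\rangle$ is bounded and continuous on $\R^n\times[0,t]$. By the symmetry of $\mathcal L$, it solves $\partial_sJ=\Delta_yJ$. Uniqueness for bounded solutions of the heat equation yields
\[
\langle\Psi,(Q_t^0\Phi)^y\rangle=J(y,t)=e^{t\Delta}[N(\cdot,t)](y).
\]
Integrate in $t$, using \eqref{dom} to exchange the integrals.
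\end{proof}

\subsection{The comparison principle}

For a positive radial function $F$ on $\R^n$, or on a ball, write $r=|x|$ and
\[
S_F(r)=-\frac{F'(r)}{2rF(r)}=-\frac{d\log F}{d(r^2)}.
\]
We call $F$ a \emph{profile} if $F=\varphi(r^2)$ with $0<\varphi\in C^\infty[0,\infty)$, and
\[
S_F\ \text{is nonincreasing},\qquad r^2S_F\ \text{is nondecreasing},\qquad\inf S_F>0.
\]
Profiles have Gaussian decay. Gaussians are profiles, and so are products of positive powers of profiles.

\begin{lem}\label{radial}
Let $F$ be a profile and $W=IF$.
\begin{itemize}
\item[(i)] $S_W$ and $F/W$ are nonincreasing.
\item[(ii)] Let $h(r,t)\geq0$ be continuous on $[0,\infty)^2$ and nondecreasing in each variable. If $Z=\int_0^\infty e^{t\Delta}[Fh(\cdot,t)]\,dt$ is finite, then $Z/W$ is nondecreasing in $r$.
\item[(iii)] $e^{-\delta r^2}W$ is a profile for every $\delta>0$.
\end{itemize}
\end{lem}

\begin{proof}
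(i) Newton's formula gives
\begin{equation}\label{newton}
-rW'=r^2A_1,\qquad(n-2)W=r^2(A_1+A_2),
\end{equation}
where $A_1=\int_0^1\tau^{n-1}F(r\tau)\,d\tau$ and $A_2=\int_1^\infty\tau F(r\tau)\,d\tau$. By the first identity, $W$ is a smooth function of $r^2$ and
\[
W(r)=\frac12\int_0^\infty\int_0^1\tau^{n-1}\varphi\big(\tau^2(r^2+\eta)\big)\,d\tau\,d\eta.
\]
Since $\varphi$ is log-convex, H\"older's inequality shows that $W$ is log-convex in $r^2$. Thus $S_W$ is nonincreasing.

Fix $r>0$ and put $\gamma=-rF'(r)/F(r)>0$. We must show that $-rW'/W\leq\gamma$. This is clear from \eqref{newton} if $\gamma\geq n$, so let $\gamma<n$. The two monotonicity properties of a profile give
\[
F(r\tau)\leq\tau^{-\gamma}F(r)\quad(\tau\leq1),\qquad F(r\tau)\geq e^{-\gamma(\tau^2-1)/2}F(r)\quad(\tau\geq1).
\]
Thus $A_1\leq F(r)/(n-\gamma)$ and $A_2\geq F(r)/\gamma$. It follows that $-rW'/W\leq(n-2)\gamma/n$.

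(ii) By truncating the variables, dominated convergence and mollification, we may make the following assumptions. The function $h$ is smooth, bounded and nondecreasing in each variable on $[0,\infty)\times\R$. It is independent of $r$ for small and for large $r$, and $\partial_th=0$ for $|t|\geq t_0$. Put
\[
Z(\cdot,s)=\int_0^\infty e^{t\Delta}[Fh(\cdot,t-s)]\,dt,\qquad s\in\R.
\]
This function is smooth and radial, it is independent of $s$ for $s\leq-t_0$, and
\[
Z_s-\Delta Z=Fh(\cdot,-s),\qquad Z_s\leq0.
\]
Uniformly in $s$, we have $Z\leq CW\leq C(1+r)^{2-n}$ and
\[
|\nabla Z|+|\nabla W|\leq C|x|^{1-n}\ast F\leq C(1+r)^{1-n}.
\]

Let $H=Z/W$, $K=F/W$, $\varrho=r^{n-1}W^2$ and
\[
\omega=\varrho H_r=r^{n-1}(Z_rW-ZW').
\]
Then $\omega\to0$ as $r\to0$ and as $r\to\infty$, uniformly in $s$. With $h=h(r,-s)$, the equation for $Z$ becomes
\begin{equation}\label{Heq}
H_s=\frac{\omega_r}{\varrho}+K(h-H).
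\end{equation}
Suppose that $\omega$ is negative somewhere in $(0,\infty)\times(-\infty,0]$. Then it attains a negative minimum over this set. At the minimum point, $\omega_s\leq0$, $\omega_r=0$ and $\omega_{rr}\geq0$. By \eqref{Heq}, $K(h-H)=H_s\leq0$ there. Since $K'\leq0$ by (i), this gives $K'(h-H)\geq0$. Differentiating \eqref{Heq} in $r$, we find at the same point
\[
0\geq\frac{\omega_s}{\varrho}=\frac{\omega_{rr}}{\varrho}+K'(h-H)+Kh_r-\frac{K\omega}{\varrho}>0.
\]
This contradiction shows that $H_r(\cdot,0)\geq0$.

(iii) For $0<\kappa<1$, the function $h(r)=F(\kappa r)/F(r)$ is nondecreasing. By (ii), so is $W(\kappa r)/W(r)$. As $\kappa$ is arbitrary, $r^2S_W$ is nondecreasing. Multiplication by $e^{-\delta r^2}$ adds $\delta$ to $S_W$, so the claim follows from (i).
\end{proof}

Let $\Phi\in\mathcal K$, and let $F$ be a positive nonincreasing smooth function of $r^2$. We write $\Phi\succeq F$ if $\langle\Psi,\Phi^y\rangle/F(|y|)$ is nondecreasing in $|y|$ for every $\Psi\in\mathcal T$. The derivative of $\Phi^y$ with respect to $|y|^2$ is $\pl\Phi^y$, so an equivalent condition is
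\begin{equation}\label{order}
\big\langle\Psi,\big(\pl+S_F(|y|)\big)\Phi^y\big\rangle\geq0\qquad\text{for all }\Psi\in\mathcal T,\ y\in\R^n.
\end{equation}

\begin{thm}[Comparison principle]\label{ThmC}
The relation $\succeq$ has the following properties.
\begin{itemize}
\item[(i)] The set $\{\Phi:\Phi\succeq F\}$ contains the positive constants and is closed under sums and positive multiples. If $\Phi\succeq F$ and $S_F\leq S_{\widetilde F}$, then $\Phi\succeq\widetilde F$.
\item[(ii)] If $\Phi_j\succeq F_j$ and $e_j\in\{0\}\cup[1,\infty)$, then $\prod_j\Phi_j^{e_j}\succeq\prod_jF_j^{e_j}$.
\item[(iii)] If $\Phi\succeq F$, $F$ is a profile and $I[\Phi(\cdot,0)]$ is finite, then $G\Phi\succeq IF$.
\item[(iv)] If $\Phi\succeq F$ and $u=\Phi(\cdot,0)$, then $-\Delta u\leq2nS_F(0)\,u$ in $\R^n$.
\end{itemize}
\end{thm}

\begin{proof}
(i) This follows from \eqref{order}, since $S_F\geq0$ and $\langle\Psi,\Phi^y\rangle\geq0$.

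(ii) Let $\Pi=\prod_j\Phi_j^{e_j}$ and $F=\prod_jF_j^{e_j}$, so that $S_F=\sum_je_jS_{F_j}$. The product rule gives
\[
\big\langle\Psi,(\pl+S_F(|y|))\Pi^y\big\rangle=\sum_{e_j\neq0}e_j\big\langle\Psi\,(\Pi/\Phi_j)^y,(\pl+S_{F_j}(|y|))\Phi_j^y\big\rangle.
\]
If $e_j\geq1$, then $\Pi/\Phi_j\in\mathcal K$, and hence $\Psi(\Pi/\Phi_j)^y\in\mathcal T$. So every term is nonnegative.

(iii) Fix $\Psi\in\mathcal T$ and put $h(|y|,t)=\langle\Psi_t,\Phi^y\rangle/F(|y|)$. This function is nondecreasing in $|y|$, because $\Psi_t\in\mathcal T$ and $\Phi\succeq F$. By Lemma \ref{pair}, it is nonnegative and nondecreasing in $t$. By Lemma \ref{inter}, the function $Z$ of Lemma \ref{radial}(ii) is $\langle\Psi,(G\Phi)^y\rangle$. Hence its quotient by $IF$ is nondecreasing.

(iv) For $z\in\R^4$ and $a>0$, the function $\Psi(X,\lambda)=e^{-a(|X-z|^2+\lambda)}$ belongs to $\mathcal T$. If $\Theta$ is tame, then as $a\to\infty$,
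\[
\langle\Psi,\Theta\rangle=\frac1{\pi^2}\int_{\R^4}e^{-a|X-z|^2}(a^2\Theta-2a\Theta_\lambda+\Theta_{\lambda\lambda})(X,0)\,dX\longrightarrow\Theta(z,0).
\]
Taking $y=0$ in \eqref{order}, we get $-\Phi_\lambda(\cdot,0)\leq S_F(0)u$. By \eqref{hess}, $-\Delta u\leq-2n\Phi_\lambda(\cdot,0)$.
\end{proof}

\subsection{Nonexistence of positive solutions when the Dirichlet problem is solvable}

We first consider solutions with bounded logarithmic derivatives.

\begin{lem}\label{main}
Assume (a), and let $f$ be dominated by $P$. Let $u$ be a smooth positive solution of $-\Delta u=f(u)$ in $\R^n$ such that $|\partial^\beta u_i|\leq C_\beta u_i$ for all $i$ and $\beta$. Then $u$ is constant.
\end{lem}

\begin{proof}
\emph{Step 1. The gain from the Dirichlet problem.} Let $U$ be a radial solution of \eqref{D}. Put $g_i=-\Delta U_i>0$ in $B_1$, and $g_i=0$ outside. Since $U_i'<0$ on $(0,1]$, the function $S_{U_i}$ is positive and continuous on $[0,1)$ and tends to $\infty$ as $r\to1$. The potential $\overline U_i=Ig_i$ equals $U_i+b_i$ in $B_1$ and $b_ir^{2-n}$ outside, where $b_i=-U_i'(1)/(n-2)>0$. Thus $S_{\overline U_i}$ is continuous and bounded on $[0,\infty)$, and $S_{\overline U_i}<S_{U_i}$ on $[0,1)$.

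It follows that there are $\theta>1$ and $\delta>0$ such that
\begin{equation}\label{gain}
\theta^2\big(S_{\overline U_i}(\theta r)+\delta\big)\leq S_{U_i}(r),\qquad0\leq r<1,\quad i=1,\dots,m.
\end{equation}
Indeed, on some interval $[r_0,1)$ this holds for all $\theta\leq2$ and $\delta\leq1$. On $[0,r_0]$ it holds for $(\theta,\delta)$ near $(1,0)$, by uniform continuity.

\emph{Step 2. A radial comparison.} Let $V_j$ be profiles with $S_{V_j}\leq S_{U_j}$ on $[0,1)$. Put $F_i=\prod_jV_j^{p_{ij}}$ and $W_i=IF_i$. We claim that
\begin{equation}\label{rc}
S_{W_i}\leq S_{\overline U_i}\quad\text{on }[0,\infty).
\end{equation}
This says that $\omega=r^{n-1}(W_i'\overline U_i-W_i\overline U_i')$ is nonnegative. We have $\omega(0)=0$. For $r\geq1$, \eqref{newton} gives $\omega=b_i(rW_i'+(n-2)W_i)>0$. On $(0,1)$,
\[
\omega'=r^{n-1}g_i\overline U_i\left(\frac{W_i}{\overline U_i}-\frac{F_i}{g_i}\right),
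\]
and $F_i/g_i$ is nondecreasing by assumption. If \eqref{rc} fails, then $\omega<0$ on an interval $(r_1,r_2)\subset(0,1)$ and $\omega$ vanishes at both ends. On this interval $W_i/\overline U_i$ decreases, so the expression in parentheses decreases. But $\omega'$ must be negative at some point of the interval and positive at a later one. This contradiction proves \eqref{rc}.

\emph{Step 3. Iteration.} Call $R>0$ \emph{good} if there are $\Phi_i\in\mathcal K$ and profiles $V_i$ such that, for all $i$,
\[
\Phi_i(\cdot,0)=u_i,\qquad\Phi_i\succeq V_i,\qquad R^2S_{V_i}(Rr)\leq S_{U_i}(r)\quad(0\leq r<1).
\]

Small radii are good. To see this, choose $A>0$ so large that every $\log u_i+A|x|^2$ is convex. Then $\Phi_i=u_i(x)e^{-A\lambda}$ belongs to $\mathcal K$. Since $(\pl+A)\Phi_i=0$, we have $\Phi_i\succeq V_i:=e^{-Ar^2}$. The last condition holds as soon as $R^2A\leq\min_i\inf S_{U_i}$.

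We show that if $R$ is good, so is $\theta R$. By \eqref{P}, $F_i=\prod_jV_j^{p_{ij}}$ is a profile. Write $u_i=If_i(u)+\ell_i$ with $\ell_i\geq0$, and define
\[
\widetilde\Phi_i=G[f_i(\Phi_1,\dots,\Phi_m)]+\ell_i,\qquad\widetilde V_i=e^{-\delta r^2/R^2}IF_i.
\]
If $f_i\equiv0$, then $\widetilde\Phi_i$ is just the positive constant $\ell_i$. By Lemma \ref{green}, $\widetilde\Phi_i\in\mathcal K$ and $\widetilde\Phi_i(\cdot,0)=u_i$. By Lemma \ref{radial}(iii), $\widetilde V_i$ is a profile.

Since $f$ is dominated by $P$, parts (i) and (ii) of Theorem \ref{ThmC} give $f_i(\Phi_1,\dots,\Phi_m)\succeq F_i$ whenever $f_i\not\equiv0$. Parts (iii) and (i) then give $\widetilde\Phi_i\succeq\widetilde V_i$. Finally, apply Step 2 to the profiles $V_j(R\,\cdot)$ and use \eqref{gain}. For $0\leq r<1$ we obtain
\[
(\theta R)^2S_{\widetilde V_i}(\theta Rr)\leq\theta^2\big(S_{\overline U_i}(\theta r)+\delta\big)\leq S_{U_i}(r).
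\]
Thus $\theta R$ is good.

There are therefore arbitrarily large good radii. For each of them, Theorem \ref{ThmC}(iv) gives
\[
0\leq-\Delta u_i\leq2nR^{-2}S_{U_i}(0)\,u_i.
\]
So every $u_i$ is harmonic and positive, and hence constant.
\end{proof}

We now prove that (a) implies \eqref{UE}. Fix the exponents in $f$ and set
\[
M[u]=\max_i\left(\frac{|\nabla u_i|^2}{u_i^2}-\frac{\Delta u_i}{u_i}\right)^{1/2}.
\]
It suffices to show that $\rho M[u](x)\leq C$ whenever $u$ is a positive solution near $\overline{B_\rho(x)}$, for any nonnegative coefficients in $f$.

Suppose instead that $\rho_kM[u^k](x_k)\to\infty$. Let $z_k$ maximize $(\rho_k-|z-x_k|)M[u^k](z)$ over $\overline{B_{\rho_k}(x_k)}$. Put $L_k=M[u^k](z_k)$ and $r_k=\frac12(\rho_k-|z_k-x_k|)$. Then $r_kL_k\to\infty$, and $M[u^k]\leq2L_k$ in $B_{r_k}(z_k)$. The functions
\[
w^k_i(x)=u^k_i(z_k+x/L_k)/u^k_i(z_k)
\]
solve a system with the same exponents, and
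\[
w_i^k(0)=1,\qquad M[w^k](0)=1,\qquad M[w^k]\leq2\quad\text{in }B_{r_kL_k}.
\]
Evaluating this system at $0$ shows that its coefficients lie in $[0,1]$. Also $e^{-2|x|}\leq w_i^k\leq e^{2|x|}$. By interior elliptic estimates, a subsequence converges in $C^2_{loc}(\R^n)$ to a positive solution $w$ of a system dominated by $P$, with $M[w](0)=1$ and $M[w]\leq2$.

For each $x_0$, the functions $w_i(x_0+\cdot)/w_i(x_0)$ take values in $[e^{-2},e^2]$ on $B_1$. They solve a system with the same exponents and with coefficients in $[0,4]$. Interior estimates give $|\partial^\beta w_i(x_0)|\leq C_\beta w_i(x_0)$. By Lemma \ref{main}, $w$ is constant, which contradicts $M[w](0)=1$.

This proves \eqref{UE}. Since $c\neq0$, system \eqref{S} has no positive constant solution. Hence (a) implies (b). It is clear that (b) implies (c).

\subsection{Solvability of the Dirichlet problem in the absence of radial solutions}

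Assume (c), and let $\Sigma=\{c\in[0,\infty)^m:\sum_ic_i=1\}$. For $c\in\Sigma$, let $U^c$ be the radial solution of
\begin{equation}\label{ivp}
-\Delta U_i=c_i\prod_{j:\,p_{ij}\neq0}(U_j^+)^{p_{ij}},\qquad U_i(0)=1.
\end{equation}
The right side is bounded and Lipschitz on $\{U_j\leq1\text{ for all }j\}$. So $U^c$ exists for all $r$ and depends continuously on $c$ and on the nonzero exponents.

By (c), there is a first radius $R(c)<\infty$ at which some component vanishes. Such a component has $c_i>0$, since otherwise $U_i^c\equiv1$. Its derivative at $R(c)$ is therefore negative. It follows that $R(c)$ is continuous, and that the sets
\[
\Sigma_i=\{c\in\Sigma:U_i^c(R(c))=0\}
\]
are closed. Each $c\in\Sigma$ belongs to some $\Sigma_i$ with $c_i>0$. The Knaster-Kuratowski-Mazurkiewicz lemma states that closed sets with this property have a common point $c$. Then $U^c(R(c)\,\cdot)$ solves \eqref{D} with coefficients $R(c)^2c$. This proves (a) and completes the proof of Theorem \ref{ThmA}.

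\section{Proof of Theorem \ref{ThmB}}

A positive superharmonic function on $\R^n$ is bounded below by a positive multiple of $(1+|x|)^{2-n}$. We use this first to exclude exponents below one. Let $(u,v)$ be a positive solution of \eqref{SM}. Since $I(u^p)\leq v$ is finite, we have $p(n-2)>2$, and so $p>1$.

Next let $\mu(R)=\min_{\overline{B_R}}u$. For $R\geq1$, the inequality $u\geq I(vu^q)$ gives
\[
\mu(R)\geq C^{-1}R^{2-n}\mu(R)^q\int_{B_R}v\,dx\geq C^{-1}R^{4-n}\mu(R)^q\geq C^{-1}\mu(R)^q.
\]
If $q<1$, it follows that $\inf u>0$. Then $vu^q\geq C^{-1}(1+|x|)^{-2}$ and $I(vu^q)=\infty$, which is impossible. Thus there is no positive solution if $p<1$ or $q<1$.

Let $\mathcal D$ be the set of $(p,q)\in[1,\infty)^2$ for which the equivalent statements of Theorem \ref{ThmA} hold for
\begin{equation}\label{SMc}
-\Delta u=c_1vu^q,\qquad-\Delta v=c_2u^p.
\end{equation}
If $c_1,c_2>0$, then $\big(u(L\,\cdot),c_1L^2v(L\,\cdot)\big)$ with $L=(c_1c_2)^{-1/4}$ solves the system with both coefficients equal to one. The set $\mathcal D$ has three properties.
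\begin{itemize}
\item It contains no point with $q\geq p_S$. Indeed, take $c_2=0$, $v\equiv1$ and a positive radial solution of $-\Delta u=u^q$.
\item If $(p,q)\in\mathcal D$, then $[1,p]\times[1,q]\subset\mathcal D$, by the last assertion of Theorem \ref{ThmA}.
\item Its complement in $[1,\infty)^2$ is closed. Indeed, positive radial solutions can be normalized to solve \eqref{ivp} with $c$ in the compact set $\Sigma$. The components of a limit of such solutions are nonnegative, superharmonic and equal to $1$ at the origin, so they are positive.
\end{itemize}
We may therefore define a nonincreasing function by
\[
q_*(p)=\min\{q\geq1:(p,q)\notin\mathcal D\}\quad(p\geq1),\qquad q_*(p)=p_S\quad(p<1).
\]
Part (i) and the characterization by the Dirichlet problem follow at once. For $(p,q)\in\mathcal D$, estimate \eqref{UE} bounds $vu^{q-1}$ and $u^p/v$. Multiplying the two bounds gives the stated estimate for $u$.

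For the remaining assertions we use the following facts. Let $(u,v)$ be a radial solution of \eqref{SMc} with $c_1=1$. As long as $u$ and $v$ are positive, they are nonincreasing, and
\begin{equation}\label{flux}
-u'\geq\frac rn\,vu^q.
\end{equation}
The function $E(r)=r^n\big(\frac12u'^2+\frac{vu^{q+1}}{q+1}\big)+\frac{n-2}2r^{n-1}uu'$ satisfies $E(0)=0$ and
\begin{equation}\label{poh}
E'=r^{n-1}u^{q+1}\left[\Big(\frac n{q+1}-\frac{n-2}2\Big)v+\frac{rv'}{q+1}\right].
\end{equation}
We prove (ii) in two cases.

\emph{Case (i).} $q_*(p)\leq q<p_S$. Then \eqref{SMc} has a positive radial solution for some $c\neq0$. If $c_1=0$, then $u$ is constant and $-\Delta v$ is a positive constant, which is impossible. If $c_2=0$, then $v$ is constant, which contradicts the theorem of Gidas and Spruck. So $c_1,c_2>0$, and rescaling gives a solution of \eqref{SM}.

\emph{Case (ii).} $p_S\leq q<p+1$. Take $c_1=1$, $c_2=\varepsilon>0$ and $u(0)=v(0)=1$. Let $[0,R)$ be the maximal interval on which $u>0$ and $v>\frac12$. There \eqref{flux} gives $u\leq C(1+r^2)^{-1/(q-1)}$, with $C$ independent of $\varepsilon$. Since $p>q-1$,
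\[
1-v(r)\leq\frac\varepsilon{n-2}\int_0^r\tau u^p(\tau)\,d\tau\leq C\varepsilon\leq\frac14
\]
for small $\varepsilon$. If $R<\infty$, it follows that $u(R)=0$, and so $E(R)\geq0$. But $E'<0$ on $(0,R)$ by \eqref{poh}. Hence $R=\infty$, and (ii) is proved.

It remains to check the stated values of $q_*$. For $p=p_S$ and $q=\frac4{n-2}$, the standard bubble gives a solution with $u=v$. For $p=p_S$ and smaller $q$ there is none, by \cite[Corollary 1.5]{DL}. Thus $q_*(p_S)=\frac4{n-2}$.

The bound $q_*\geq\frac{6-n}{n-2}$ holds by definition if $n=4$. Let $n=3$, and suppose that $q:=q_*(p)<3$. By (ii) there is a positive radial solution. As in \eqref{newton}, it satisfies $-ru'\leq u$ and $-rv'\leq v$. By \eqref{poh},
\[
E'\geq r^2vu^{q+1}\Big(\frac2{q+1}-\frac12\Big)>0.
\]
On the other hand, \eqref{flux} gives $r^2vu^{q-1}\leq3$, so $E\leq Cru^2$. Since $v\geq v(1)/r$ for $r\geq1$, we also get $u^{q-1}\leq C/r$. This is impossible if $q=1$. If $1<q<3$, it gives $ru^2\to0$, which contradicts $E(r)\geq E(1)>0$ for $r\geq1$. The proof of Theorem \ref{ThmB} is complete.

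\section{Proof of Corollary \ref{Cor}}

Suppose that the system has a positive solution. In (i), the finiteness of $I(u_{i+1}^{p_i})$ forces $p_i>1$, as at the beginning of Section 3. So \eqref{P} holds in both cases. By Theorem \ref{ThmA}, system \eqref{S} has a positive radial solution $U$ for some $c\neq0$. For $A_i,L>0$, the functions $A_iU_i(L\,\cdot)$ solve \eqref{S} with coefficients $\tilde c$, where, if all $c_i$ are positive,
\begin{equation}\label{resc}
\log\tilde c=\log c+(\mathrm{Id}-P)\log A+2(\log L)(1,\dots,1)^{T}.
\end{equation}

\emph{Case (i).} If $c_{i+1}=0$, then $U_{i+1}$ is constant. So $-\Delta U_i$ is constant, which forces $c_i=0$. Going around the cycle would give $c=0$. Hence all $c_i$ are positive. Since $\det(\mathrm{Id}-P)=1-\prod_ip_i\neq0$, we can arrange $\tilde c=(1,\dots,1)$ in \eqref{resc}.

\emph{Case (ii).} If $c_2=0$, then $U_2$ is constant, and $-\Delta U_1$ is a positive multiple of $U_1^a$. This is impossible for $a=0$ and, by \cite{GS}, for $1\leq a<p_S$. In the same way $c_1\neq0$. If the two rows of $\mathrm{Id}-P$ differ, we can arrange $\tilde c=(1,1)$ in \eqref{resc}.

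If the rows agree, then $a+p=q+b=:\sigma>1$, and $(w,w)$ solves the system whenever $-\Delta w=w^\sigma$. For $\sigma<p_S$ this equation has a positive radial solution in $B_1$ with zero boundary values. Then (a) would hold, contradicting the existence of a positive entire solution. So $\sigma\geq p_S$, and the equation has a positive radial solution in $\R^n$. This proves Corollary \ref{Cor}.

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. \textbf{24} (2011), 899--916.

\bibitem{AS} S. N. Armstrong and B. Sirakov, \emph{Nonexistence of positive supersolutions of elliptic equations via the maximum principle}, Comm. Partial Differential Equations \textbf{36} (2011), 2011--2047.

\bibitem{BB} J. Bennett and N. Bez, \emph{Generating monotone quantities for the heat equation}, arXiv:1509.01949.

\bibitem{BG} M.-F. Bidaut-V\'eron and H. Giacomini, \emph{A new dynamical approach of Emden-Fowler equations and systems}, Adv. Differential Equations \textbf{15} (2010), 1033--1082.

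\bibitem{Bu} S. Buchholz, \emph{Phase transitions for a class of gradient fields}, arXiv:1909.03021.

\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, \emph{Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth}, Comm. Pure Appl. Math. \textbf{42} (1989), 271--297.

\bibitem{DL} W. Dai and Z. Liu, \emph{Classification of nonnegative solutions to static Schr\"odinger-Hartree and Schr\"odinger-Maxwell equations with combined nonlinearities}, arXiv:1811.07191.

\bibitem{DLQ} W. Dai, Z. Liu and G. Qin, \emph{Classification of nonnegative solutions to static Schr\"odinger-Hartree-Maxwell type equations}, arXiv:1909.00492.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem{GY} A. G\"oing-Jaeschke and M. Yor, \emph{A survey and some generalizations of Bessel processes}, Bernoulli \textbf{9} (2003), 313--349.

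\bibitem{GHPY} Y. Guo, Y. Hu, S. Peng and T. Yuan, \emph{Classification of positive solutions to the critical Lane-Emden system}, arXiv:2610.27875.

\bibitem{Li} C. Li, \emph{A degree theory approach for the shooting method}, arXiv:1301.6232.

\bibitem{MW} L. Mei and J. Wei, \emph{A proof of the fractional Lane-Emden conjecture}, arXiv:2610.10188.

\bibitem{Mi} E. Mitidieri, \emph{A Rellich type identity and applications}, Comm. Partial Differential Equations \textbf{18} (1993), 125--151.

\bibitem{MSS} A. Montaru, B. Sirakov and Ph. Souplet, \emph{Proportionality of components, Liouville theorems and a priori estimates for noncooperative elliptic systems}, arXiv:1312.1380.

\bibitem{OAI} OpenAI, \emph{The subcritical H\'enon-Lane-Emden conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I: Elliptic equations and systems}, Duke Math. J. \textbf{139} (2007), 555--579.

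\bibitem{RZ} W. Reichel and H. Zou, \emph{Non-existence results for semilinear cooperative elliptic systems via moving spheres}, J. Differential Equations \textbf{161} (2000), 219--243.

\bibitem{Se} M. Sellke, \emph{Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality}, arXiv:2402.18737.

\bibitem{SZ} J. Serrin and H. Zou, \emph{Non-existence of positive solutions of Lane-Emden systems}, Differential Integral Equations \textbf{9} (1996), 635--653.

\bibitem{So} Ph. Souplet, \emph{The proof of the Lane-Emden conjecture in four space dimensions}, Adv. Math. \textbf{221} (2009), 1409--1427.

\bibitem{H} \emph{A proof of the Hartree Lane-Emden conjecture}, preprint, arXiv:2612.26313.

\end{thebibliography}

\end{document}
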